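\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mp}{\mathscr{M}^+}
\newcommand{\pr}{\partial}
\newcommand{\veps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Black hole initial data with almost optimal mass]
{Black hole initial data with arbitrary horizon and almost optimal mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the results of Mantoulidis--Schoen, Cabrera Pacheco--Miao and
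Li--Mantoulidis on the mass of apparent horizons. We show that (i) if a closed
Riemannian manifold of dimension $n\ge2$, possibly disconnected, is the outermost
horizon of some asymptotically flat manifold with non-negative scalar curvature,
then it is the outermost horizon of one whose ADM mass is arbitrarily close to the
lower bound in the Riemannian Penrose inequality; (ii) for $n=2,3$, this happens
exactly when the manifold is orientable, has no flat component, and satisfies
$\lambda_1(-\Delta+\frac12R)\ge0$. We also realize large classes of simply
connected manifolds of dimension $n\ge5$ as outermost horizons.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Mantoulidis and Schoen \cite{MS} discovered that almost equality in the Riemannian
Penrose inequality says nothing about the shape of the horizon. Starting from a metric
$g$ on $S^2$ with $\lambda_1(-\Delta+K)>0$, they build an asymptotically flat manifold
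of almost optimal mass in two steps:
\begin{enumerate}
\item[1)] A path from $g$ to a round metric is turned into a collar of positive scalar
curvature, whose slices are mean convex and have almost constant area.
\item[2)] A Schwarzschild end is attached to the round side of the collar.
\end{enumerate}
The first step confines the method to a single sphere, and to metrics in the path
component of the round one. Our purpose is to remove both restrictions.

Let $(\Sigma,g)$ be a closed Riemannian manifold of dimension $n\ge2$, not necessarily
connected. An \emph{admissible extension} of $(\Sigma,g)$ is a complete, connected,
one-ended, asymptotically flat $(n+1)$-manifold $M$ with non-negative scalar curvature,
such that $\pr M$ is minimal and isometric to $(\Sigma,g)$, and every closed minimal
hypersurface in $M$ lies in $\pr M$. Here a closed minimal hypersurface is the compact
support of a stationary integral varifold that is smooth and embedded off a closed set of
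dimension at most $n-7$; it is smooth if $n\le6$. The \emph{Bartnik mass}
$m_B(\Sigma,g)$ is the infimum of the ADM masses of admissible extensions. The
Riemannian Penrose inequality gives
\be\label{penrose}
m_B(\Sigma,g)\ \ge\ m_*(g):=\frac12\left(\frac{\vol(g)}{\omega_n}\right)^{(n-1)/n},
\ee
where $\omega_n$ is the volume of the unit $n$-sphere. It is due to Huisken--Ilmanen
\cite{HI} and Bray \cite{Bray} for $n=2$, to Bray--Lee \cite{BL} for $n\le6$, and to
Bi--Zhu \cite{BZ} in general.

Equality in \eqref{penrose} is known for all horizon metrics on $S^2$ \cite{MS,ChM}.
Cabrera Pacheco and Miao \cite{CM} proved it for metrics of positive scalar curvature on
$S^3$, and for those on $S^n$ that are induced by star-shaped embeddings in $\R^{n+1}$;
see also \cite{CCGP}. The closest work to ours is that of Li and Mantoulidis \cite{LM}.
They proved equality for all horizon metrics on $S^3$, and extended the two steps above to
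all dimensions. They also computed, in great generality, a relaxed mass for which the
boundary need only be outer-minimizing, but the extensions used for this contain other
minimal hypersurfaces. They list three cases in which $m_B$ is unknown: disconnected
horizons of dimension $2$ or $3$, three-manifolds other than $S^3$, and higher
dimensional horizons apart from special metrics on spheres.

It is also unclear when an admissible extension exists. The manifold $\Sigma$ must admit
positive scalar curvature \cite{GS,Gal}, and Dahl and Larsson \cite{DL} asked whether this
suffices for a bounding manifold. They realized unit normal bundles of submanifolds of
Euclidean space of codimension at least three. Li and Zhang \cite{LZ} raised a similar
question for spherical space forms such as the Poincar\'e sphere.

Let $\lambda_1(g)$ be the least eigenvalue of $-\Delta_g+\frac12R(g)$, where $R(g)$ is the
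scalar curvature. Our main results are the following.

\begin{thm}\label{main}
Let $n\ge2$, and suppose that $(\Sigma^n,g)$ has an admissible extension. Then for every
$m>m_*(g)$ it has an admissible extension $M$ such that
\begin{enumerate}[(i)]
\item the complement of a compact subset of $M$ is isometric to an end of the spatial
Schwarzschild manifold of mass $m$,
\item $M$ carries a proper Morse function $\phi\ge0$ with $\phi^{-1}(0)=\pr M$, whose other
level sets have positive mean curvature at their regular points and are eventually the
symmetric spheres of that end, and
\item if $n\ge3$, then $M$ is diffeomorphic to the given extension.
\end{enumerate}
\end{thm}

By \eqref{penrose}, therefore, \emph{the Bartnik mass of every horizon equals $m_*(g)$},
in every dimension. In low dimensions we can also say exactly which $(\Sigma,g)$ occur.

\begin{thm}\label{main-2}
Let $n=2$ or $3$. Then $(\Sigma^n,g)$ has an admissible extension if and only if $\Sigma$
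is orientable, $\lambda_1(g)\ge0$, and no component of $(\Sigma,g)$ is flat.
\end{thm}

Thus the Penrose inequality in dimension three is sharp for any number of black holes of
prescribed shapes and sizes. Moreover, every closed orientable three-manifold admitting
positive scalar curvature is an outermost horizon, which answers the question of
\cite{DL} for orientable three-manifolds.

\begin{thm}\label{main-3}
\begin{enumerate}[(a)]
\item Let $\Sigma$ be closed and simply connected, of dimension $n\ge5$. Suppose that it
is a spin boundary, or that it is a non-spin oriented boundary. Then some metric of
positive scalar curvature on $\Sigma$ has an admissible extension. If
$n\not\equiv1,2\pmod 8$, a closed simply connected $n$-manifold is an outermost horizon if
and only if it is an oriented boundary.
\item For $k\ge2$ there is a metric of positive scalar curvature on $S^{4k-1}$ that has
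admissible extensions, none of which is diffeomorphic to $S^{4k-1}\times[0,\infty)$.
\end{enumerate}
\end{thm}

By (b), critical points must be allowed in Theorem \ref{main}(ii) even when $\Sigma$ is a
sphere. We do not determine which metrics have an admissible extension when $n\ge4$; see
the end of Section \ref{sec-proof}.

We keep the second step of \cite{MS}, and in the first we replace collars by cobordisms
with mean convex level sets, in the spirit of the monotone cobordances of \cite{LM}. The
key point is to stop the volume from growing along such a cobordism. We shrink the whole
cobordism, and store the volume of the horizon in long thin fingers that hardly expand.
The existence results come from a surgery that preserves mean convexity and also works in
codimension two.

The cobordisms are introduced in Section \ref{sec-bands}. In Section \ref{sec-psi} we
extract one from an arbitrary admissible extension, using a theorem of White \cite{White}.
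Section \ref{sec-finger} contains the finger construction and Section \ref{sec-surgery}
the surgery. The three theorems are proved in Section \ref{sec-proof}.

\section{Mean convex cobordisms}\label{sec-bands}

\subsection{Metrics and functions}

Let $g_*$ denote the unit round metric on a sphere. Let $\Mp(\Sigma)$ be the set of
metrics with $\lambda_1(g)>0$. We call two metrics \emph{isotopic} if they lie in the same
path component of $\Mp(\Sigma)$. For a function $N>0$ put
\[
B(g,N)=R(g)-2N^{-1}\Delta_gN .
\]
Then $g\in\Mp$ if and only if $B(g,N)>0$ for some $N$. For $G=N^2dt^2+g_t$, the slices have
shape operator $A=\frac1{2N}g_t^{-1}\dot g_t$ and mean curvature $H=\tr A$, and
\be\label{scal}
R(G)=B(g_t,N)-2N^{-1}\pr_tH-H^2-|A|^2 .
\ee
Under a conformal change,
\be\label{conf}
\begin{split}
e^{2w}B(e^{2w}g,N)={}&B(g,N)-2(n-1)\Delta w-(n-1)(n-2)|\nabla w|^2\\
&-2(n-2)\langle\nabla w,\nabla\log N\rangle .
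\end{split}
\ee
The next lemma is known; see \cite{AFH} for a stronger statement.

\begin{lemma}\label{lma-conf}
Every $g\in\Mp$ is isotopic to a conformal metric of positive scalar curvature. Any two
conformal metrics in $\Mp$ are isotopic.
\end{lemma}

\begin{proof}
Suppose $B(g,N)>0$, and let $g_s=N^{2s/(n-1)}g$ for $0\le s\le1$. By \eqref{conf},
\[
N^{2s/(n-1)}B(g_s,N^{1-s})=B(g,N)+\tfrac{n}{n-1}s(2-s)|\nabla\log N|^2>0,
\]
and $B(g_1,1)=R(g_1)$. The condition $R(u^{4/(n-2)}g)>0$ is convex in $u$, and for $n=2$
the condition $R(e^{2w}g)>0$ is convex in $w$. This gives the second claim.
\end{proof}

Let $\phi$ be a smooth function on a Riemannian manifold $(W^{n+1},G)$. For a hyperplane
$P\subset T_xW$ write $\Delta_P\phi=\tr_P\nabla^2\phi$. We say that $\phi$ is
\emph{mean convex} at $x$ if $\Delta_P\phi>0$ for all $P\subset\ker d\phi_x$, and
\emph{$n$-convex} at $x$ if $\Delta_P\phi>0$ for all $P$; compare \cite{Gro,HL}. At a
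regular point, mean convexity says that the level set has $H>0$ with respect to
$\nabla\phi$. At a critical point it forces the Hessian to have at least two positive
eigenvalues. We use the following elementary facts.
\begin{itemize}
\item On compact sets, both conditions survive $C^2$-small changes of $\phi$ and
$C^1$-small changes of $G$. An $n$-convex function is strictly subharmonic.
\item $\Delta_P(\chi\circ\phi)=\chi'\Delta_P\phi+\chi''\,|d\phi|_P|^2$. So mean convexity
is preserved if $\chi'>0$. If $\phi$ is mean convex on a compact set, then
$e^{\lambda\phi}$ is $n$-convex there for large $\lambda$.
\item Let $\rmax(a,b)=\frac12(a+b+\mu(a-b))$, where $\mu$ is smooth and convex and equals
$|\cdot|$ outside a suitably small interval. Then $\rmax$ of two $n$-convex functions is
$n$-convex.
\item For $P\subset\ker d\phi$, replacing $G$ by $e^{2w}G$ replaces $\Delta_P\phi$ by
\be\label{confH}
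e^{-2w}\big(\Delta_P\phi+n\langle\nabla w,\nabla\phi\rangle\big).
\ee
\end{itemize}

\begin{defn}\label{def-band}
A \emph{band} from $(\Sigma_0,g_0)$ to $(\Sigma_1,g_1)$ is a compact Riemannian manifold
$(W,G)$ with $R(G)>0$ and $\pr W=\pr_-W\sqcup\pr_+W$, together with a smooth function
$\phi\ge0$, such that
\begin{enumerate}[(i)]
\item $\pr_-W=\phi^{-1}(0)$ is minimal and isometric to $(\Sigma_0,g_0)$, and $d\phi\neq0$
along it,
\item $\pr_+W$ is isometric to $(\Sigma_1,g_1)$ and has $H>0$ with respect to the outward
normal, and
\item $\phi$ is mean convex on $W\setminus\pr_-W$.
\end{enumerate}
We write $g_0\prec g_1$ if such a band exists. For an \emph{initial band} we only require
$R(G)\ge0$, with strict inequality near $\pr_+W$.
\end{defn}

Since $\phi$ has no interior maximum, every component of $W$ meets $\pr_+W$.

\begin{lemma}\label{lma-strict}
Suppose $(W,G,\phi)$ is as in the definition of a band, except that $\pr_+W$ and the level
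sets of $\phi$ at regular points are only assumed to have $H\ge0$. Suppose that $\phi$ has
positive outward derivative on $\pr_+W$. Then $e^{2\delta\phi^2}G$ is a band for all small
$\delta>0$.
\end{lemma}

\begin{proof}
Positive scalar curvature persists. By \eqref{confH} the weak inequalities become strict
off $\pr_-W$. The conditions at critical points and along $\pr_-W$ are unaffected.
\end{proof}

\subsection{Gluing lemma}

Part (a) below is a familiar smoothing of corners \cite{Miao}. We use the interpolation of
Perelman \cite{Per}, because it also controls the mean curvature.

\begin{lemma}\label{lma-glue}
Let $W_1,W_2$ induce the same metric on a common closed part $S$ of their boundaries, and
have positive scalar curvature near $S$. Suppose that the mean curvatures of $S$, with
respect to the normal pointing from $W_1$ into $W_2$, satisfy $H_1>H_2$.
\begin{enumerate}[(a)]
\item After a change in an arbitrarily small neighborhood $U$ of $S$, the metrics form a
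smooth metric on $W_1\cup W_2$ with positive scalar curvature in $U$.
\item Suppose also that $H_2>0$, and that $\phi_i\ge0$ is a proper function on $W_i$, mean
convex along $S$, with $\phi_1>0$ on $S$ and $\phi_2^{-1}(0)=S$. Then we can also obtain a
smooth function $\phi\ge0$ with zero set $\phi_1^{-1}(0)$, which is mean convex in $U$ and
is an increasing reparametrization of $\phi_i$ on $W_i\setminus U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the signed distance to $S$. We begin with the function in (b). For small $s_0$
and large $\lambda$, both $e^{\lambda s}$ and $e^{\lambda\phi_i}$ are $n$-convex on
$W_i\cap\{|s|\le s_0\}$. On these two collars put
\[
\Phi_1=\rmax(e^{\lambda\phi_1},\,C_1e^{\lambda s}-C_2),\qquad
\Phi_2=\rmax(e^{\lambda\phi_2}-1,\,\veps e^{\lambda s}).
\]
Choose $C_1,C_2,\veps>0$ so that the second arguments dominate at $s=0$ and the first ones
at $|s|=s_0$. Continue $\Phi_i$ to $W_i$ by its first argument. Let $\phi=\Phi_1-1$ on
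$W_1$ and $\phi=\veps^{-1}C_1\Phi_2-C_2-1$ on $W_2$. Near $S$ both expressions equal
$C_1e^{\lambda s}-C_2-1$, and $\phi>0$ on $W_2$ if $\veps$ is small. It remains to smooth
the metric so that $s$ stays mean convex.

Write the metric as $ds^2+g_s$, and let $\dot g_\pm$ be the one-sided derivatives at $s=0$.
On $[-\delta,\delta]$ replace $g_s$ by the cubic polynomial in $s$ having the same values
and first derivatives at $\pm\delta$. Then, in $C^2(S)$, we have $g_s=g_0+O(\delta)$ and
\[
\dot g_s=\frac{\delta-s}{2\delta}\dot g_-+\frac{\delta+s}{2\delta}\dot g_++O(\delta),
\qquad \ddot g_s=\frac{\dot g_+-\dot g_-}{2\delta}+O(1).
\]
By \eqref{scal} the scalar curvature there is $(H_1-H_2)/\delta+O(1)$, and the slices have
$H\ge H_2-O(\delta)$. The new metric is $C^1$ and piecewise smooth. Now $H$ does not
involve $\ddot g_s$, and the scalar curvature is affine in $\ddot g_s$. Hence a
sufficiently fine mollification in $s$ near $s=\pm\delta$ preserves the strict
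inequalities.
\end{proof}

\begin{coro}\label{coro-glue}
\begin{enumerate}[(a)]
\item A band (or initial band) from $g_0$ to $g_1$ and a band from $g_1$ to $g_2$ can be
joined to a band (or initial band) from $g_0$ to $g_2$. The metrics and level sets are
unchanged away from the interface.
\item Suppose there is an initial band from $g$ to $(S^n,\rho^2g_*)$, and
$2m>\rho^{n-1}$. Then $g$ has an admissible extension satisfying (i) and (ii) of
Theorem \ref{main}.
\end{enumerate}
\end{coro}

\begin{proof}
(a) Multiply the metric of the second band by $e^{2\delta\chi(\phi_2)}$, where $\chi(y)=y$
near $0$ and $\chi$ is supported near $0$. For small $\delta$, \eqref{confH} shows that
$\phi_2$ is now mean convex everywhere and that $0<H_2<H_1$. Apply Lemma \ref{lma-glue}.

(b) On $[\rho,\infty)\times S^n$, the metric
\[
\big(1-2\mu(r)r^{1-n}\big)^{-1}dr^2+r^2g_*
\]
has scalar curvature $2n\mu'r^{-n}$, and its slices have
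$H=\frac nr(1-2\mu r^{1-n})^{1/2}$. Choose $\mu$ non-decreasing, with $\mu'(\rho)>0$,
$2\mu(r)<r^{n-1}$, and $\mu=m$ for large $r$. We may take $2\mu(\rho)$ as close to
$\rho^{n-1}$ as we wish, so Lemma \ref{lma-glue} applies with $\phi_2=r-\rho$. We get a
manifold $M$ with a proper function $\phi$ that is mean convex off $\pr M=\phi^{-1}(0)$.
A small perturbation makes $\phi$ Morse.

Suppose that $\phi$ had a positive maximum $y$ on a closed minimal hypersurface. Take
$\lambda$ large, and take $\chi$ convex, vanishing up to $e^{\lambda y/2}$ and strictly
increasing afterwards. The first variation along $\nabla\chi(e^{\lambda\phi})$ is then
positive, which is absurd. So $M$ is admissible.
\end{proof}

\subsection{Collars}

The two collars below are those of \cite{MS} and of \cite{ChM,LM}, respectively.

\begin{lemma}\label{lma-collar}
Let $g,g'\in\Mp(\Sigma)$ be isotopic, and suppose that each component of $\Sigma$ has
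larger volume for $g'$ than for $g$. Then there is a band $\Sigma\times[0,1]$ from $g$ to
$g'$ with $\phi=t$, whose slices near both ends are umbilic.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected. For a suitable $c>1$ there is a smooth path
$g_t\in\Mp$ of constant volume from $g$ to $c^{-1}g'$, constant near its ends. After
pulling back by diffeomorphisms, we may assume that its volume form is constant (Moser's
argument; see \cite[Lemma 4.1]{CM}). Let $N_t$ be a smooth family of positive first
eigenfunctions, and put
\[
G=\Lambda^2N_t^2dt^2+\big(1+(c-1)t^2\big)g_t .
\]
The slices have $H=0$ for $t=0$ and $H>0$ for $t>0$. By \eqref{scal},
$R(G)\ge2c^{-1}\lambda_1(g_t)-O(\Lambda^{-2})$, which is positive for large $\Lambda$.
\end{proof}

\begin{lemma}\label{lma-degenerate}
If $\lambda_1(g)\ge0$ and no component of $(\Sigma,g)$ is Ricci-flat, then there is an
initial band from $g$ to a metric in $\Mp(\Sigma)$.
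\end{lemma}

\begin{proof}
Again let $\Sigma$ be connected. Along the Ricci flow of a metric that is not Ricci-flat,
$\lambda_1$ has positive derivative at time $0$ \cite[Lemma 2.1]{LM}. After normalizing as
above, we get a path $g_s$, $0\le s\le s_0$, with $g_0=g$, constant volume form, and
$\lambda_1(g_s)\ge cs$. Let $N_s$ be its first eigenfunctions and put
\[
G=\Lambda^2N_{t^2}^2dt^2+(1+t^4)g_{t^2},\qquad 0\le t\le\sqrt{s_0}.
\]
Then $A=O(t/\Lambda)$ and $H=2nt^3/(\Lambda N_{t^2}(1+t^4))$. By \eqref{scal},
$R(G)\ge(c'-C\Lambda^{-2})t^2$ with $c'>0$. Take $\Lambda$ large.
\end{proof}

We call $g\in\Mp(\Sigma)$ \emph{extendable} if there is a band from $g$ to a round metric
on $S^n$. Bands can be rescaled, so Lemma \ref{lma-collar} and Corollary \ref{coro-glue}
have the following consequences.
\begin{itemize}
\item Round metrics are extendable, and extendability is invariant under isotopy.
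\item If $g_0,g_1\in\Mp$, $g_0\prec g_1$ and $g_1$ is extendable, then so is $g_0$.
\item Every extendable metric has an admissible extension.
\end{itemize}

By adding collars at both ends and perturbing $\phi$, we can put a band ending at a round
sphere in \emph{normal form}. This means that $\phi:W\to[0,1]$ is Morse,
$\phi^{-1}(1)=\pr_+W$, and the level sets near $\pr W$ are regular and umbilic. The
critical points have index at most $n-1$. So $W$ is obtained from $S^n\times[0,1]$ by
attaching handles of index at least $2$, and is simply connected. In particular,
\be\label{oriented}
\text{if $\Sigma$ has an extendable metric, then $\Sigma$ is an oriented boundary.}
\ee

\section{Mean convex functions on admissible extensions}\label{sec-psi}

Throughout this section $(M,G)$ is an admissible extension of $(\Sigma,g)$. Let $M_0$ be
the compact region between $\Sigma$ and a coordinate sphere $S$. We take $S$ so large that
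$|x|^2$ is strictly convex near $S$, and the metric of $S$ is isotopic to a round one.

Recall that the level set flow of a compact set $K$ is the largest family of closed sets
$K_t$, starting at $K$, that stays disjoint from every smooth compact mean curvature flow
from which it is initially disjoint. We use the following result, in a manifold that is
compact apart from an asymptotically flat end.

\begin{thm}[{\cite[Theorem 11.1]{White}}]\label{thm-white}
Let $K$ be a compact domain with smooth boundary of positive mean curvature in a Riemannian
$(n+1)$-manifold. If $K_\infty=\bigcap_tK_t$ is not empty, then $\pr K_\infty$ is a closed
minimal hypersurface, with singular set of dimension at most $n-7$.
\end{thm}

The next lemma is a version with minimal boundary of results of Gromov \cite{Gro} and
White \cite{White2}. The use of a smallest zero set is borrowed from complex analysis
\cite{HST}.

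\begin{lemma}\label{lma-psi}
There is a smooth function $\psi\ge0$ on $M_0$ that vanishes exactly on $\Sigma$ and is
$n$-convex elsewhere.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of smooth functions $\psi\ge0$ on $M_0$ that vanish on $\Sigma$
and are $n$-convex wherever they are positive. By continuity they satisfy
$\Delta_P\psi\ge0$ everywhere. So $\mathcal P$ is closed under $C^\infty$-convergent sums,
and some $\psi\in\mathcal P$ has the smallest zero set $Z\supset\Sigma$. Fix $\chi$ with
$\chi=0$ on $(-\infty,0]$ and $\chi',\chi''>0$ on $(0,\infty)$. The function
$\chi(|x|^2-C)$, for suitable $C$, shows that $Z\cap S=\emptyset$.

Fill in $\Sigma$ by a compact manifold $M'$, for instance a copy of $M_0$ capped by a ball,
and extend $G$ smoothly over it. Put $Z'=Z\cup M'$. We claim:
\begin{itemize}
\item[$(*)$] if $f|_{Z'}$ has a local maximum at $x$, then $f$ is not mean convex at $x$.
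\end{itemize}
This is clear in the interior of $M'$. It holds on $\Sigma$ because $\Sigma$ is minimal.
Suppose that it fails at $x\in Z\setminus\Sigma$. Replace $f$ by
$e^{\lambda f}-d(x,\cdot)^4$ plus a constant. We may then assume that $f$ is $n$-convex on
a small closed ball $D$ about $x$, that $f(x)>0$, and that $f<0$ at the points of $Z\cap D$
outside the open ball $D'$ of half the radius. Let $\zeta\ge0$ be a cutoff function
supported in the interior of $D$ and equal to $1$ on $D'$. The compact set
$\{f\ge0\}\cap(D\setminus D')$ misses $Z$, so $\psi$ is $n$-convex on it. Hence
$\zeta\chi(f)+C\psi\in\mathcal P$ for large $C$. This function is positive at $x$, contrary
to the choice of $Z$. This proves $(*)$.

Let $S_t$ be a smooth compact mean curvature flow, initially disjoint from $Z'$, and let
$d$ be the distance to $S_t$. Where $d$ is small and positive, it is smooth and satisfies
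$\pr_td\ge\Delta d-Cd$. At a point of $Z'$ nearest to $S_t$, applying $(*)$ to $-d$ gives
$\Delta d\ge0$. So the distance from $S_t$ to $Z'$ decays at most exponentially, and they
never meet. It follows that $Z'\subset K_\infty$, where $K=M'\cup M_0$.

Since $M'\subset K_\infty$, we have $\pr K_\infty\subset M$. By Theorem \ref{thm-white} and
admissibility, $\pr K_\infty\subset\Sigma$. But $M\setminus\Sigma$ is connected and
$K_\infty$ is compact. Hence $K_\infty=M'$, and so $Z=\Sigma$.
\end{proof}

\begin{prop}\label{prop-extract}
There are extendable metrics $g'$, arbitrarily $C^2$-close to $g$, with an initial band
$\Sigma\times[0,1]$ from $g$ to $g'$. The band from $g'$ to a round sphere can be taken
diffeomorphic to $M_0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\Sigma'\subset M_0$ be the normal graph of a small positive function
over a component of $\Sigma$. The maximum of $\psi$ on the region between them is attained
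at a point of $\Sigma'$. There $\pr_\nu\psi\ge0$ and
$0\ge\Delta_{\Sigma'}\psi=\Delta_P\psi-H\pr_\nu\psi$, with $P$ the tangent plane. Hence
$\Sigma'$ has $H>0$ somewhere.

It follows that the Jacobi operator $L$ of the component has first eigenvalue $\mu\ge0$.
Let $u>0$ be a first eigenfunction. As in \cite{Gal}, consider
\[
(w,h)\mapsto\Big(H(\operatorname{graph}w)-h,\ \int wu\Big),\qquad
(w,h)\in C^{2,\alpha}\times\R .
\]
Its linearization $(w,h)\mapsto(Lw-h,\int wu)$ is invertible. The preimages of $(0,t)$ are
graphs $w_t$ of constant mean curvature $h(t)$. The derivative $\dot w_0$ is a positive
multiple of $u$ if $\mu=0$, and of $L^{-1}1>0$ if $\mu>0$. So the graphs foliate a collar
$\{0\le t\le t_1\}$, on which we write $G=N^2dt^2+g_t$. We have $h(0)=0$, and $h(t)>0$ for
$t>0$ by the first paragraph. By \eqref{scal},
\[
B(g_t,N)\ge2h'(t)/N .
\]
Since $\log h\to-\infty$ as $t\to0$, there are arbitrarily small $t_0$ with
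\be\label{t0}
h'(t_0)>4n(n+2)\frac{\max N}{\min N}\,h(t_0).
\ee
Choose such a $t_0$ for each component, and let $M_1=M_0\setminus\{t<t_0\}$.

\emph{Step 2.} Let $3c>0$ be the minimum of $\psi$ outside $\{t<t_1\}$. We may assume that
$\psi<c$ on $\{t\le t_0\}$. For large $\lambda$ and small $\veps$, the function
$\theta=2c+\veps(e^{\lambda t}-e^{\lambda t_0})$ is $n$-convex and less than $3c$ on
$\{t_0\le t\le t_1\}$. Put $\phi_2=\rmax(\psi,\theta)-2c$ there, and $\phi_2=\psi-2c$ on
the rest of $M_1$. Then $\phi_2\ge0$ is $n$-convex and vanishes exactly on $\{t=t_0\}$.

Now replace $G$ by $(1-\delta\chi(\psi-c'))^{4/(n-1)}G$, where $\chi$ is as in
Lemma \ref{lma-psi} and $0<c'<\min_{M_1}\psi$. This does not change $G$ near $\Sigma$. As
$\psi$ is strictly subharmonic, the scalar curvature stays non-negative and becomes
positive on $M_1$. Let $g'$ be the new metric on $\{t=t_0\}$, and let $N_0=N(t_0,\cdot)$.
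For small $\delta$, the properties of $t$, $\phi_2$ and $S$ persist, the leaf $\{t=t_0\}$
has $0<H<2h(t_0)$, and $B(g',N_0)\ge h'(t_0)/N_0$. Thus $\{t\le t_0\}$ is an initial band
from $g$ to $g'\in\Mp$.

\emph{Step 3.} On each component let $\kappa=h(t_0)\max N$, which we may assume is at most
$1$. Consider
\[
N_0^2d\sigma^2+e^{2\kappa(\sigma^2-1)}g',\qquad 0\le\sigma\le1 .
\]
The slices have $H=2n\kappa\sigma/N_0$, which exceeds $2h(t_0)$ at $\sigma=1$. By
\eqref{scal} and \eqref{t0}, the scalar curvature is at least
$h'(t_0)/N_0-4n(n+2)\kappa/N_0^2>0$. Glue this collar to $M_1$ by Lemma \ref{lma-glue}. The
result is a band from $e^{-2\kappa}g'$ to $S$. Hence $g'$ is extendable.
\end{proof}

\section{Controlling the volume}\label{sec-finger}

The next proposition is the heart of Theorem \ref{main}. On each slice, the construction
is a conformal form of the cylindrical necks of \cite{GL}.

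\begin{prop}\label{prop-finger}
Let $n\ge3$, let $g\in\Mp(\Sigma)$ be extendable, and let $V>\vol(g)$. Then there is a band
from $g$ to a round sphere of volume $V$. It can be taken diffeomorphic to any given band
from $g$ to a round sphere.
\end{prop}

\begin{proof}
By Lemmas \ref{lma-conf} and \ref{lma-collar}, we may start from a band $(W,G,\phi)$ in
normal form, from a metric $g_0$ of positive scalar curvature isotopic to $g$, to a round
metric $g_1$. The points of $\pr_-W$ whose gradient lines end at critical points lie in
finitely many submanifolds of dimension at most $n-2$. So from each component $\Sigma_i$
some gradient line $\gamma_i$ reaches $\pr_+W$. We modify $W$ in disjoint neighborhoods of
these lines. Let $\gamma$ be one of them. The flow of $\nabla\phi/|\nabla\phi|^2$ gives
coordinates $(t,x)$ near $\gamma=\{x=0\}$, with $t=\phi$.

We use that, for any $\delta,r>0$, there is a cutoff function $\zeta:\R^n\to[0,1]$ supported
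in $\{|x|<r\}$, equal to $1$ near $0$, and satisfying
\be\label{logcut}
|x||\pr\zeta|+|x|^2|\pr^2\zeta|\le\delta .
\ee
A slowly varying function of $\log|x|$ will do.

\emph{Step 1: making the level sets umbilic along $\gamma$.} Let $\Theta_t$ be the
trace-free part of $\nabla^2\phi|_{\ker d\phi}$ at $\gamma(t)$. It vanishes for $t$ near
$0$ and $1$. Replace $\phi$ by $\phi-\frac12\zeta(x)\Theta_t(x,x)$, with $\zeta$ as in
\eqref{logcut} and $r=\delta$. The gradient changes by $O(\delta)$, and the Hessian by
$-\zeta\Theta_t+O(\delta)$. The trace of $\Theta_t$ on the new tangent planes is
$O(\delta)$. So $\phi$ stays mean convex for small $\delta$. The curve $\gamma$ is still a
gradient line, and the level sets are now umbilic along it. In the flow coordinates of the
new $\phi$, after a linear change of $x$,
\[
G=N^2dt^2+g_t,\qquad (g_t)_{ij}=a(t)^2\delta_{ij}+O(|x|).
\]
Let $J=dV_{g_t}/dV_{g_0}$, so that $\pr_t\log J=NH$ and $J\ge1$. Fix $\eta\in(0,1)$ such
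that $(\max J)^\eta\vol(g)<V$ for all the lines $\gamma_i$. Below, $c$ and $C$ denote
positive constants depending only on the data fixed so far.

\emph{Step 2: the finger.} Let $\alpha=(n-2)/2$. We shall choose $r_1$ and $\delta$ small,
and then $\veps$ small, with $\veps^{1/\alpha}<r_1$. Let $\zeta_1(x)$ be a cutoff function
equal to $1$ for $|x|\le r_1$ and supported in $\{|x|<2r_1\}$. Let $\xi=(1-\eta)\zeta$,
where $\zeta$ satisfies \eqref{logcut} with $r=\frac12\veps^{1/\alpha}$. Choose $r_2>0$
such that $\xi=1-\eta$ for $|x|\le r_2$. For $0<\tau\le r_2$ put
\[
\varrho=(|x|^2+\tau^2)^{1/2},\qquad v=\veps\varrho^{-\alpha},\qquad u=1+\zeta_1v,
\]
and define
\[
\hat G=N^2dt^2+\hat g_t,\qquad \hat g_t=e^{2w}g_t=u^{2/\alpha}J^{-2\xi/n}g_t .
\]
Note that $v\ge1$ on the support of $\xi$. Since $u$ and $\xi$ do not depend on $t$,
\be\label{hatA}
\hat A=A-\frac{\xi H}{n}\,\mathrm{Id},\qquad \hat H=(1-\xi)H .
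\ee
So $\phi$ is still mean convex off $\pr_-W$, and the boundary conditions of a band still
hold.

We claim that $R(\hat G)>0$ for all $\tau$. For the Euclidean Laplacian,
\[
-\Delta\varrho^{-\alpha}=\alpha\varrho^{-\alpha-4}(\alpha|x|^2+n\tau^2)
\ge\alpha^2\varrho^{-\alpha-2}.
\]
Hence, for small $r_1$, on $\{|x|\le r_1\}$ we have
\[
-\frac{\Delta_{g_t}u}{u}\ge c\,\frac vu\,\varrho^{-2},\qquad
\frac{|\nabla u|}{u}\le C\,\frac vu\,\varrho^{-1}.
\]
Write $w=w_1+w_2$, where $w_1=\alpha^{-1}\log u$ and $w_2=-\frac\xi n\log J$. Then
\[
-2(n-1)\Delta w_1-(n-1)(n-2)|\nabla w_1|^2=-\frac{2(n-1)}{\alpha}\frac{\Delta u}{u}.
\]
The function $w_2$ vanishes unless $v/u\ge\frac12$. Since $|x|\ge\tau$ wherever
$\nabla\xi\ne0$, we get from \eqref{logcut} that
$\varrho|\nabla w_2|+\varrho^2|\nabla^2w_2|\le C(\delta+r_1)$. For small $r_1$ and
$\delta$, \eqref{conf} therefore gives
\be\label{Bhat}
e^{2w}B(\hat g_t,N)\ge B(g_t,N)+c\,\frac vu\,\varrho^{-2}\qquad\text{on }\{|x|\le r_1\}.
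\ee
We distinguish three regions.
\begin{itemize}
\item Where $|x|\le r_1$ and $v<1$, we have $\xi=0$ and $|1-e^{-2w}|\le Cv$. By
\eqref{scal}, \eqref{hatA} and \eqref{Bhat},
$R(\hat G)-R(G)\ge cv\varrho^{-2}-Cv\ge0$, if $r_1$ is small.
\item Where $v\ge1$, we have $e^{2w}\le C\veps^{2/\alpha}\varrho^{-2}$. So \eqref{Bhat}
gives $B(\hat g_t,N)\ge c\veps^{-2/\alpha}$, if $r_1$ is small. The remaining terms of
\eqref{scal} are bounded by $C$, by \eqref{hatA}. Hence $R(\hat G)>0$ for small $\veps$.
\item Where $|x|\ge r_1$, the metric $\hat G$ tends to $G$ in $C^2$ as $\veps\to0$,
uniformly in $\tau$.
\end{itemize}
This proves the claim. The same estimates with $N$ replaced by $1$ show that the boundary
metrics $\hat g_0$ and $\hat g_1$ have positive scalar curvature. They are conformal to
$g_0$ and $g_1$, hence isotopic to them.

\emph{Step 3: volumes.} All parameters are now fixed except for $\tau=\tau_i$, one for each
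line $\gamma_i$. We have
\[
dV_{\hat g_t}=u^{n/\alpha}J^{1-\xi}\,dV_{g_0}.
\]
Outside the sets $\{|x|\le r_2\}$, the volumes of $\hat g_0$ and $\hat g_1$ are bounded by
a constant $C'$ independent of the $\tau_i$. Inside them,
$dV_{\hat g_1}=J^\eta dV_{\hat g_0}$. The $\hat g_0$-volume of $\{|x|\le r_2\}$ is
continuous in $\tau$, and tends to infinity as $\tau\to0$ because
$u^{n/\alpha}\ge\veps^{n/\alpha}\varrho^{-n}$. So for every large $T$ we can choose the
$\tau_i$ such that
\[
\vol(\Sigma_i,\hat g_0)=T\vol(\Sigma_i,g)\quad\text{for all }i .
\]
For large $T$ we then have
\[
\vol(\hat g_1)\le C'+(\max J)^\eta\,T\vol(g)<TV .
\]
Rescale $\hat G$ so that the boundary volumes are multiplied by slightly more than $1/T$.
Lemma \ref{lma-collar} now provides collars from $g$ to $\pr_-W$, and from $\pr_+W$ to a
round sphere of volume $V$. Join the three bands by Corollary \ref{coro-glue}.
\end{proof}

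\section{Mean convex surgeries}\label{sec-surgery}

Mean convex handles go back to Lawson and Michelsohn \cite{LaM}. We need them together
with positive scalar curvature, and in codimension two. We obtain them by collapsing a
small sphere along a hypersurface, as in the bubbles of Witten \cite{Wit} and the invariant
metrics of Wiemeler \cite{Wie}.

\subsection{Collapsing a small sphere}

Fix smooth functions $\beta$ and $F$ on $[0,\infty)$ with the following properties.
\begin{itemize}
\item $\beta(\sigma)=\sigma^2/2$ near $0$, $\beta''\ge0$, and $\beta'=1$ on $[1,\infty)$.
\item $F=\sin$ on $[0,1]$, $F=1$ on $[2,\infty)$, $F'\ge0$, and $F''\le-cF'$ on $[1,2]$
for some $c>0$.
\end{itemize}
Let $Q$ be a Riemannian manifold with compact boundary $\Gamma$. Near $\Gamma$ its metric
is $dr^2+h_r$, where $r$ is the distance to $\Gamma$. For $p\ge1$, let $Q_\veps$ be
$Q\times S^p$ with each sphere over $\Gamma$ collapsed to a point. Give it the metric
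\[
G_\veps=ds^2+h_{r(s)}+f(s)^2g_*,\qquad r(s)=\veps\beta(s/\veps),\quad
f(s)=\veps F(s/\veps),
\]
for $0\le s\le2\veps$, continued by the product metric of $Q\times S^p(\veps)$. Here
$S^p(\veps)$ is the round sphere of radius $\veps$. Near $s=0$, $r$ is a smooth function of
$s^2$. So $G_\veps$ and the projection $\pi:Q_\veps\to Q$ are smooth.

\begin{lemma}\label{lma-collapse}
For small $\veps$ the following hold, with $c>0$ independent of $\veps$.
\begin{enumerate}[(a)]
\item $R(G_\veps)>0$ where $s\le\veps$, and $R(G_\veps)\ge R(Q)\circ\pi$ elsewhere.
\item There is a tensor $E$ supported in $\{s\le2\veps\}$ such that, for every function
$\psi$ on $Q$,
\[
\nabla^2(\psi\circ\pi)=\pi^*\nabla^2\psi+(\pr_r\psi)E .
\]
If a hyperplane $P$ contains the tangent space of the fiber of $\pi$, then $\tr_PE\ge0$,
and $\tr_PE\ge c/\veps$ where $s\le\veps$. At $s=0$ this applies to every $P$.
\end{enumerate}
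\end{lemma}

\begin{proof}
Let $\mathrm{II}=\frac12\pr_rh_r$. Then
\[
R(G_\veps)=R(ds^2+h_{r(s)})-2p\,\frac{f''+r'f'\tr\mathrm{II}}{f}
+p(p-1)\frac{1-f'^2}{f^2}.
\]
The last term is non-negative. For $s\le\veps$ the first term is $O(\veps^{-1})$, the ratio
$r'f'/f$ lies between two positive multiples of $\veps^{-1}$, and $-f''/f=\veps^{-2}$. For
$s\ge\veps$ the first term is $R(Q)$, and $f''+f'\tr\mathrm{II}\le(C-c/\veps)f'\le0$. This
proves (a).

Comparing the two Hessians componentwise gives the formula in (b), with
\[
E=r''ds^2-(1-r'^2)\,\mathrm{II}+r'ff'g_* .
\]
Here $r''\ge0$, and the middle term is bounded and vanishes for $s\ge\veps$. The last term
contributes $p\,r'f'/f$ to the trace. At $s=0$, the tensor $E$ equals $\veps^{-1}G_\veps$
on the normal space of $\Gamma$. This space has dimension $p+1\ge2$, so it meets every
hyperplane nontrivially.
\end{proof}

Note that at a regular point of $\psi\circ\pi$, the tangent plane of the level set is one
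of the hyperplanes covered by (b).

\subsection{Surgery in both directions}

\begin{prop}\label{prop-surgery}
Let $p\ge1$, $q\ge2$ and $p+q=n$. Let $(X^q,g_X)$ be a manifold of positive scalar
curvature and $x_0\in X$. There is $\veps_0>0$ with the following property. Suppose that
$(\Sigma,g)$ has positive scalar curvature and contains an open set isometric to
$X\times S^p(\veps)$, with $\veps<\veps_0$. Let $\Sigma'$ be obtained by surgery on
$\{x_0\}\times S^p$ with the product framing. Then $\Sigma'$ has a metric $g'$ of positive
scalar curvature that is extendable if and only if $g$ is.
\end{prop}

\begin{proof}
Let $\rho$ be the distance from $o=(x_0,0)$ in the product $X\times\R$, and let $t$ be the
second coordinate. For a small $a$, chosen below, let $Q=\{\rho\ge a\}$. Define $g'$ by
applying the collapsing construction to $Q\cap\{t=0\}$, and keeping $g$ on the rest of
$\Sigma$. By Lemma \ref{lma-collapse}(a), $g'$ has positive scalar curvature for small
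$\veps$. We show that the trace of the surgery is a band in either direction, up to isotopy
of the boundary metrics. Outside $X\times S^p$ we use the metric $dt^2+g$.

\emph{From $g'$ to $g$.} Take the part $0\le t\le1$ of $Q_\veps$, with $\phi=t\circ\pi$.
The scalar curvature is positive. By reflection symmetry both boundaries are totally
geodesic, and they carry the metrics $g'$ and $g$. We have $\nabla^2t=0$ and
$\pr_rt=t/\rho\ge0$. By Lemma \ref{lma-collapse}(b), the level sets have $H\ge0$ at regular
points. The only critical point lies over $(x_0,a)$. There $s=0$ and $\pr_rt=1$, so $\phi$
is mean convex. Now apply Lemma \ref{lma-strict}.

\emph{From $g$ to $g'$.} We use the part $-1\le t\le0$. There $\pr_rt$ has the wrong sign,
and we correct this with the function $\rho^{1/2}$. Its Hessian has eigenvalues asymptotic
to $-\frac14\rho^{-3/2}$ (once) and $\frac12\rho^{-3/2}$ ($q$ times). Since $q\ge2$, it has
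positive trace on all hyperplanes of $X\times\R$ for $0<\rho\le2r_1$, where $r_1<1/3$ is
small.

Choose a function $b\ge0$ with compact support in $\{r_1/2<\rho<3r_1\}$ that is positive on
$\{r_1\le\rho\le2r_1\}$. Give $X\times\R$ the metric
\[
dt^2+e^{2\delta\hat b}g_X,\qquad \hat b(x,t)=\int_0^tb(x,t')\,dt' .
\]
It is unchanged on $\{\rho\le r_1/2\}$, and it still induces $g_X$ on $\{t=0\}$. Fix
$\delta$ so small that it and its slices have positive scalar curvature, for this and all
smaller $\delta$, and that $\rho^{1/2}$ keeps the above property. Now
$\nabla^2t=\delta b\,e^{2\delta\hat b}g_X\ge0$, and this tensor has positive trace on all
hyperplanes where $b>0$. Let $\zeta(\rho)$ be a cutoff function equal to $1$ for
$\rho\le r_1$ and to $0$ for $\rho\ge2r_1$. For small $\eta>0$, the Hessian of
\[
\psi=1+t+\eta\,\zeta(\rho)\rho^{1/2}
\]
has positive trace on all hyperplanes for $0<\rho\le2r_1$. Fix
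$a<\min(r_1/4,\eta^2/16)$. Then $\pr_\rho\psi\ge-1+\frac12\eta\rho^{-1/2}>0$ for
$a\le\rho\le2a$. Form $Q_\veps$ with the new metric, and put $\phi=\psi\circ\pi$. We check
the hypotheses of Lemma \ref{lma-strict}.

For $0<s\le2\veps$ we have $d\phi\ne0$. So Lemma \ref{lma-collapse}(b) applies to every
$P\subset\ker d\phi$ on $\{s\le2\veps\}$. It gives $\Delta_P\phi\ge c/\veps-C>0$ for
$s\le\veps$, and $\Delta_P\phi\ge\tr_{\pi_*P}\nabla^2\psi>0$ for $\veps\le s\le2\veps$. On
the rest of $\{\rho\le2r_1\}$ the metric is a product. If $\nu$ is a unit normal of $P$,
then
\[
\Delta_P\phi=\Delta\psi-\nabla^2\psi(\pi_*\nu,\pi_*\nu)>0,
\]
because $|\pi_*\nu|\le1$. Everywhere else $\phi=1+t$, and its level sets have
$H=q\delta b\ge0$.

The boundary $\{t=-1\}$ is totally geodesic, and its metric is isotopic to $g$. The
boundary $\{t=0\}$ has metric $g'$ and $H=q\delta b\ge0$. The outward derivative of $\phi$
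there is positive, since $\rho$ is even in $t$. So Lemma \ref{lma-strict} applies. All
smallness conditions depended only on $(X,g_X,x_0)$ and $p$.
\end{proof}

\subsection{Merging spheres}

The next lemma replaces Proposition \ref{prop-finger} when $n=2$. The idea is to stretch
the spheres into long thin tubes and to join them tip to tip.

\begin{lemma}\label{lma-merge}
Let $n\ge2$. Let $\Sigma$ be a disjoint union of $k$ spheres, and let $g\in\Mp(\Sigma)$ be
isotopic to a round metric on each. For every $V>\vol(g)$ there is a band from $g$ to a
round sphere of volume $V$.
\end{lemma}

\begin{proof}
Give $[-1,1]\times\R/4\mathbb Z$ the metric $dz^2+\cos^2z\,dt^2$, of curvature $1$. Choose
points $z_1<\dots<z_{k-1}$ dividing $[-1,1]$ into intervals whose lengths are proportional
to the volumes of the $k$ spheres. Let $Q$ be the complement of the open discs of small
radius $a$ about the points $(z_j,0)$. Its boundary $\Gamma$ consists of the $k-1$ small
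circles and the two sides $z=\pm1$. Let $W$ be the part $0\le t\le1$ of $Q_\veps$, with
$p=n-1$, and let $\phi=t\circ\pi$. The scalar curvature is positive, and both boundaries
are totally geodesic.

The level curves of $t$ in $Q$ are geodesics, so $\nabla^2t$ vanishes on $\ker dt$. Near
the two sides, $\pr_rt=0$. Near the small circles $\pr_rt$ has the sign of $t$, because
$\cos^2z\,\dot t$ is constant along geodesics. By Lemma \ref{lma-collapse}(b), the level
sets of $\phi$ have $H\ge0$ at regular points. The critical points of $\phi$ lie on the
small circles, at points where $\pr_rt=|\nabla t|\ge1$. So $\phi$ is mean convex there for
small $\veps$. Lemma \ref{lma-strict} makes $W$ a band, at the cost of an arbitrarily small
change of the metric on $\pr_+W$.

Before this change, each boundary component is obtained by applying the collapsing
construction to an interval, of length $\ell$ say. It is a rotationally symmetric sphere
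whose scalar curvature is non-negative and somewhere positive. So it lies in $\Mp$, and it
is isotopic to a round sphere by Lemma \ref{lma-conf}. Its volume is
$\omega_{n-1}\veps^{n-1}(\ell+O(\veps))$. There is one such sphere in $\pr_+W$, with
$\ell=2$. There are $k$ in $\pr_-W$, whose lengths differ from those of the chosen
intervals by at most $2a$.

Take $a$ and then $\veps$ small, and rescale. Then each component of $\pr_-W$ has larger
volume than the corresponding component of $(\Sigma,g)$, while $\pr_+W$ has volume less
than $V$. Add a collar at each end.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{main-2} and \ref{main-3}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $V$ with $\vol(g)<V<\omega_n(2m)^{n/(n-1)}$. Proposition \ref{prop-extract} gives an
initial band from $g$ to an extendable metric $g'$ with $\vol(g')<V$.

If $n\ge3$, Proposition \ref{prop-finger} gives a band from $g'$ to a round sphere of
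volume $V$, diffeomorphic to $M_0$. If $n=2$, then $\Sigma$ is orientable by
\eqref{oriented}, and admits positive curvature by Lemma \ref{lma-conf}. So it is a union
of spheres. By uniformization and Lemma \ref{lma-conf}, $g'$ is isotopic to a round metric
on each, and Lemma \ref{lma-merge} gives the required band.

Corollary \ref{coro-glue} joins the two bands and attaches the Schwarzschild end. For
$n\ge3$ we have only attached products to $M_0$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Suppose that an admissible extension exists. By Proposition \ref{prop-extract}, $g$ is a
$C^2$-limit of extendable metrics. So $\lambda_1(g)\ge0$, and $\Sigma$ is orientable by
\eqref{oriented}. Each component admits positive scalar curvature, and therefore admits no
flat metric \cite{GL2}.

Conversely, Ricci-flat metrics are flat in these dimensions. By Lemma \ref{lma-degenerate}
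and Corollary \ref{coro-glue}, it suffices to show that every metric in $\Mp(\Sigma)$ is
extendable when $\Sigma$ is orientable. For $n=2$ this follows from Lemma \ref{lma-merge},
as in the previous proof.

Let $n=3$. Marques \cite{Marques} proved that the metrics of positive scalar curvature on a
closed connected orientable three-manifold form a path connected space modulo
diffeomorphisms. With Lemma \ref{lma-conf}, this shows that either all metrics in
$\Mp(\Sigma)$ are extendable or none is. In the first case call $\Sigma$ \emph{good}.
Unions of spheres are good by Lemma \ref{lma-merge}. By Perelman's classification (see
\cite{Marques}), each component of $\Sigma$ is a connected sum of spherical space forms and
copies of $S^1\times S^2$.

Let $Y\neq S^3$ be one of the summands. We choose an effective, locally free, isometric
circle action on $Y$ with its standard metric.
\begin{itemize}
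\item If $Y=S^1\times S^2$, we rotate the first factor. There is no exceptional orbit.
\item If $Y=S^3/\Pi$ with $\Pi$ not cyclic, we may assume $\Pi\subset U(2)$
\cite[Section 4.4]{Th}. The Hopf action descends to $Y$.
\item If $Y$ is a lens space of order $\ell\ge2$, a two-torus acts effectively and
isometrically on it. In a suitable basis of its lattice, the two isotropy circles are
generated by $(1,0)$ and $(\ell',\ell)$, with $1\le\ell'<\ell$. The circle generated by
$(0,1)$ acts with at most one exceptional orbit, of order $\ell'$.
\end{itemize}
In each case the quotient $O$ is a two-sphere with cone points, and the quotient metric
$g_O$ has positive curvature by O'Neill's formula.

Let $X$ be a small disc of regular points of $O$. Choose a connection form $\vartheta$ that
is flat over $X$. For small $\veps$, the metric $g_O+\veps^2\vartheta^2$ on $Y$ has scalar
curvature $R(g_O)-O(\veps^2)>0$, and it contains $X\times S^1(\veps)$. Form the connected
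sum with the other summands away from this set, keeping the scalar curvature positive
\cite{GL}. Proposition \ref{prop-surgery}, with $p=1$ and $q=2$, now shows that $\Sigma$ is
good provided that it becomes good when $Y$ is replaced by $Y'$. Here $Y'$ is the result of
the surgery on a regular orbit.

The manifold $Y'$ is a connected sum of lens spaces, whose orders are those of the
exceptional orbits of $Y$ \cite{Heil}. Indeed, its orbit space is a disc whose boundary
consists of fixed points. Arcs separating the cone points lift to two-spheres. A disc with
one cone point of order $j$ lifts to a lens space of order $j$, and a disc without cone
points lifts to $S^3$.

So $S^1\times S^2$ is replaced by $S^3$, a non-cyclic space form by finitely many lens
spaces, and a lens space by one of smaller order. After finitely many steps we reach a
union of spheres. Hence $\Sigma$ is good.
\end{proof}

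\begin{proof}[Proof of Theorem \ref{main-3}]
We use Chernysh's form of the Gromov--Lawson surgery theorem \cite[Theorem 1.2]{EF}. Let
$S^p\times\R^q\subset\Sigma$ be an open embedding with $q\ge3$, and let $X\subset\R^q$ be a
ball with a fixed torpedo metric, which has positive scalar curvature. The theorem implies
that, for every $\veps>0$, every metric of positive scalar curvature on $\Sigma$ can be
deformed through such metrics to one that is the product $S^p(\veps)\times X$ on that
subset. By Proposition \ref{prop-surgery}, the class of manifolds having an extendable
metric of positive scalar curvature is therefore closed under surgeries on $p$-spheres,
$1\le p\le n-3$.

Consequently, let $Y^{n+1}$ be obtained from a disc by attaching handles of index between
$2$ and $n-2$. Then $\pr Y$ has a metric of positive scalar curvature with a band to a round
sphere, and this band is diffeomorphic to $Y$ minus an open disc.

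(a) By interior surgeries as in \cite{GL}, $\Sigma$ bounds a simply connected $Y$ for which
$\pi_2(\Sigma)\to\pi_2(Y)$ is onto. Then $H_1(Y)=0$, and $H^j(Y)=0$ for $j\ge n-1$ by
duality. By Smale's theorem on minimal handle decompositions \cite{Smale}, $Y$ has handles
of the required indices. This proves the first statement. If $n\not\equiv1,2\pmod8$, a spin
manifold that is an oriented boundary is a spin boundary \cite{ABP}. The second statement
follows from this, Proposition \ref{prop-extract} and \eqref{oriented}.

(b) We follow the argument by which Gromov--Lawson \cite{GL2} and Carr \cite{Carr}
distinguish metrics on spheres. Let $n=4k-1$. There is a parallelizable manifold $Y^{4k}$
with non-zero signature and boundary $S^n$, obtained from a disc by attaching $2k$-handles
\cite{KM}. As $2\le2k\le n-2$, we get a metric $g$ of positive scalar curvature on $S^n$
and a band $W$ from $g$ to a round sphere, diffeomorphic to $Y$ minus a disc. In
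particular, $g$ has admissible extensions.

Suppose that one of them is diffeomorphic to $S^n\times[0,\infty)$. Then
Proposition \ref{prop-extract} gives a second band $W'$ from $g$ to a round sphere, which
becomes contractible when that sphere is capped by a disc. Multiply the metric of $W$ by
$e^{-2\delta\chi(\phi)}$, with $\chi$ as in the proof of Corollary \ref{coro-glue}(a). By
Lemma \ref{lma-glue}(a), we can now glue $W'$ to $W$ along $(S^n,g)$, and cap both round
ends by hemispheres. The result is a closed manifold $\hat Y$ of positive scalar curvature.

The manifold $\hat Y$ is the union of $Y$ and a contractible manifold. So it is spin, its
Pontryagin classes below the top degree vanish, and its signature is not zero. Its
$\hat A$-genus is then a non-zero multiple of its signature. This contradicts
Lichnerowicz's theorem.
\end{proof}

We close with what is left open. For $n\ge4$, Theorem \ref{main} reduces the computation of
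$m_B(\Sigma,g)$ to the question of whether any admissible extension exists. By
Proposition \ref{prop-extract}, for $g\in\Mp(\Sigma)$ the answer depends only on the
isotopy class of $g$. It is natural to ask whether it is always yes when $\Sigma$ is an
oriented boundary. We have neither proved nor disproved this. It would imply that every
metric of positive scalar curvature on an oriented boundary extends to a compact manifold
of positive scalar curvature with minimal boundary. To our knowledge, this is open even for
$S^n$, $n\ge4$.

\begin{thebibliography}{99}

\bibitem{ABP} D. W. Anderson, E. H. Brown and F. P. Peterson, \emph{The structure of the
Spin cobordism ring}, Ann. of Math. \textbf{86} (1967).

\bibitem{AFH} G. Antonelli, G. Frenck and B. Hanke, \emph{Spaces of metrics with positive
spectral scalar curvature}, arXiv:2607.28467.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions},
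arXiv:2605.00680.

\bibitem{Bray} H. L. Bray, \emph{Proof of the Riemannian Penrose inequality using the
positive mass theorem}, J. Differential Geom. \textbf{59} (2001).

\bibitem{BL} H. L. Bray and D. A. Lee, \emph{On the Riemannian Penrose inequality in
dimensions less than eight}, Duke Math. J. \textbf{148} (2009).

\bibitem{CCGP} A. J. Cabrera Pacheco, C. Cederbaum, P. Gehring and A. Pe\~nuela D\'iaz,
\emph{Constructing electrically charged Riemannian manifolds with minimal boundary,
prescribed asymptotics, and controlled mass}, J. Geom. Phys. \textbf{185} (2023).

\bibitem{CM} A. J. Cabrera Pacheco and P. Miao, \emph{Higher dimensional black hole initial
data with prescribed boundary metric}, arXiv:1505.01800.

\bibitem{Carr} R. Carr, \emph{Construction of manifolds of positive scalar curvature},
Trans. Amer. Math. Soc. \textbf{307} (1988).

\bibitem{ChM} A. Chau and A. Martens, \emph{Exterior Schwarzschild initial data for
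degenerate apparent horizons}, arXiv:2004.09060.

\bibitem{DL} M. Dahl and E. Larsson, \emph{Outermost apparent horizons diffeomorphic to
unit normal bundles}, arXiv:1606.08418.

\bibitem{EF} J. Ebert and G. Frenck, \emph{The Gromov--Lawson--Chernysh surgery theorem},
arXiv:1807.06311.

\bibitem{Gal} G. J. Galloway, \emph{Rigidity of marginally trapped surfaces and the
topology of black holes}, Comm. Anal. Geom. \textbf{16} (2008).

\bibitem{GS} G. J. Galloway and R. Schoen, \emph{A generalization of Hawking's black hole
topology theorem to higher dimensions}, Comm. Math. Phys. \textbf{266} (2006).

\bibitem{Gro} M. Gromov, \emph{Plateau--Stein manifolds}, arXiv:1811.04316.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected
manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem{GL2} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac
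operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity
and the Levi problem}, Indiana Univ. Math. J. \textbf{62} (2013).

\bibitem{HST} T. Harz, N. Shcherbina and G. Tomassini, \emph{On defining functions and
cores for unbounded domains I}, Math. Z. \textbf{286} (2017).

\bibitem{Heil} W. Heil, \emph{Elementary surgery on Seifert fiber spaces}, Yokohama
Math. J. \textbf{22} (1974).

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the
Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math.
\textbf{77} (1963).

\bibitem{LaM} H. B. Lawson and M.-L. Michelsohn, \emph{Embedding and surrounding with
positive mean curvature}, Invent. Math. \textbf{77} (1984).

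\bibitem{LM} C. Li and C. Mantoulidis, \emph{Metrics with $\lambda_1(-\Delta+kR)\ge0$ and
flexibility in the Riemannian Penrose inequality}, arXiv:2106.15709.

\bibitem{LZ} C. Li and B. Zhang, \emph{On the topology of stable minimal hypersurfaces in a
homeomorphic $S^4$}, arXiv:2503.19313.

\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons},
Classical Quantum Gravity \textbf{32} (2015).

\bibitem{Marques} F. C. Marques, \emph{Deforming three-manifolds with positive scalar
curvature}, Ann. of Math. \textbf{176} (2012).

\bibitem{Miao} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a
hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002).

\bibitem{Per} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with
big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. \textbf{30} (1997).

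\bibitem{Smale} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84}
(1962).

\bibitem{Th} W. P. Thurston, \emph{Three-Dimensional Geometry and Topology}, Vol. 1,
Princeton Univ. Press, 1997.

\bibitem{White} B. White, \emph{The size of the singular set in mean curvature flow of
mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000), 665--695.

\bibitem{White2} B. White, \emph{Which ambient spaces admit isoperimetric inequalities for
submanifolds?}, arXiv:0804.4012.

\bibitem{Wie} M. Wiemeler, \emph{Circle actions and scalar curvature}, Trans. Amer. Math.
Soc. \textbf{368} (2016).

\bibitem{Wit} E. Witten, \emph{Instability of the Kaluza--Klein vacuum}, Nuclear Phys. B
\textbf{195} (1982).

\end{thebibliography}

\end{document}
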